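\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tspan}{T_{\operatorname{span}}}
\newcommand{\Tcvx}{T_{\operatorname{span}}^{\operatorname{cvx}}}
\newcommand{\Mo}{M^{\circ}}
\newcommand{\mass}{\mathfrak{m}}

\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{cor}[thm]{{\sc Corollary}}
\newtheorem{lem}[thm]{{\sc Lemma}}
\newtheorem{prop}[thm]{{\sc Proposition}}
\newtheorem{definition}[thm]{{\sc Definition}}

\title[Weak solutions of the Monge--Amp\`ere Cauchy problem]
{The Cauchy problem for the homogeneous Monge--Amp\`ere equation:
existence and flexibility of weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

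\begin{document}

\begin{abstract}
We prove that on every compact K\"ahler manifold the initial value problem
for geodesics in the space of K\"ahler metrics has a bounded weak solution,
for a positive time, for all smooth Cauchy data. This includes the data for
which no classical solution exists. Whenever the initial velocity is not
constant there are infinitely many solutions. The lifespan of a smooth
geodesic is inherited, in the weak sense, by all nearby data, and every
non-trivial smooth geodesic branches at each of its points. Already on
Riemann surfaces the solutions cannot in general be continuous. We also show
that for toric data the weak lifespan can exceed the convex lifespan by an
arbitrary amount. The solutions are obtained by a convex integration scheme
that stays inside the class of plurisubharmonic functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n$.
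This article concerns the existence of solutions to the initial value problem
(IVP) for geodesics of the Mabuchi--Semmes--Donaldson metric \cite{Ma,Se,Do} on
$$
\calH_\omega=\{\vp\in C^\infty(M)\,:\,\omega_\vp:=\omega+\ddbar\vp>0\}.
$$
The IVP is a Cauchy problem for the homogeneous complex Monge--Amp\`ere
equation (HCMA). Rubinstein and Zelditch \cite{RZ1,RZ2,RZ3} asked which data
admit a solution, how to construct it, and how long it lives. A classical
solution is harmonic along the leaves of a foliation, so the problem resembles
Hadamard's Cauchy problem for the Laplacian. Accordingly, real-analytic data
can be solved by the Cauchy--Kovalevskaya theorem, while a dense set of data
admits no $C^3$ solution \cite[Theorem 1.5]{RZ3}.

The geodesics used in K\"ahler geometry, however, are weak solutions in the
sense of pluripotential theory. For these the existence question is
raised again in Darvas' recent survey \cite[\S5]{Da2}. The analogy with the Laplacian, whose
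weak solutions are all classical, suggests that most data are unsolvable. We
show that, on the contrary, \emph{all smooth data are solvable}.

\subsection{Existence of weak solutions and the lifespan of the HCMA}

Put $S_T=[0,T]\times\RR$, with coordinate $\tau=s+\sqrt{-1}\,t$, and let
$\pi_2:S_T\times M\to M$ be the projection. The Cauchy problem is
\begin{equation}\label{HCMA}
(\pi_2^\star\omega+\ddbar\vp)^{n+1}=0\ \text{ on } S_T\times M,\qquad
\vp|_{s=0}=\vp_0,\qquad \partial_s\vp|_{s=0}=\dot\vp_0 .
\end{equation}
The \emph{lifespan} $\Tspan$ is the supremum of the $T$ for which
\eqref{HCMA} has a $\pi_2^\star\omega$-plurisubharmonic (psh) solution
\cite[Definition 1.2]{RZ3}.

By a \emph{bounded weak geodesic} on $[0,T]$ we mean a bounded function
$\vp_s(x)$, independent of $t$ and continuous in $s$ in the uniform norm, that
is $\pi_2^\star\omega$-psh on the interior of $S_T\times M$ and solves the
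HCMA there in the sense of Bedford--Taylor \cite{BT}. The current
$(\pi_2^\star\omega+\ddbar\vp)^n$ is then non-zero, since its slices have full
volume. A \emph{smooth geodesic} is one that is smooth on $[0,T]\times M$ and
lies in $\calH_\omega$.

\begin{thm}\label{ExistenceThm}{\rm (Existence for all smooth data)}
Let $\vp_0\in\calH_\omega$. There are $k\in\mathbb N$ and $c>0$ such that for
every non-zero $\dot\vp_0\in C^\infty(M)$ there is a bounded weak geodesic on
$[0,T]$, where $T=c/\|\dot\vp_0\|_{C^k}$, that satisfies
\begin{equation}\label{DataEq}
0\le \vp_s-\vp_0-s\dot\vp_0\le Cs^2\quad\text{on }[0,T]\times M
\end{equation}
for some constant $C$. In particular, $\Tspan>0$ for all smooth Cauchy data.
If $\dot\vp_0$ is not constant, such geodesics have infinitely many different
restrictions to $[0,T']$, for every $T'\in(0,T]$.
\end{thm}

By \eqref{DataEq}, the Cauchy data are attained uniformly and at every point.
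Theorem \ref{ExistenceThm} is obtained by rescaling from the next result,
applied to the constant geodesic.

\begin{thm}\label{StabilityThm}{\rm (Stability of the lifespan)}
The Cauchy data of a smooth geodesic on $[0,T_0]$ have a neighborhood in
$\calH_\omega\times C^\infty(M)$ on which $\Tspan\ge T_0$. For all data in this
neighborhood and all $T<T_0$, the conclusions of Theorem \ref{ExistenceThm}
hold on $[0,T]$.
\end{thm}

The closest earlier result is due to Xiao \cite{Xi}. Answering the uniqueness
question of \cite[\S5]{Da2}, Xiao constructed distinct bounded weak geodesic
rays on $\PP^1$ with the same initial point and initial tangent. Here the
tangent is prescribed arbitrarily and the manifold is arbitrary. Moreover,
uniqueness turns out to fail for every non-constant smooth velocity, even a
real-analytic one. By contrast, $C^3$ solutions are unique
\cite[Theorem 1.1]{RZ3}.

Bounded weak geodesics are metric geodesics of the completion of
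$\calH_\omega$ \cite{Da1}. For the geometry of that space we obtain the
following.

\begin{cor}\label{BranchCor}{\rm (Extension and branching)}
(i) For all $\vp_0\in\calH_\omega$ and $\dot\vp_0\in C^\infty(M)$ there is a
bounded weak geodesic satisfying \eqref{DataEq} on a two-sided interval
$[-T,T]$.

(ii) Every smooth geodesic on $[-a,0]$ whose velocity is a non-constant function on $M$
extends past $s=0$, as a bounded weak geodesic, in infinitely many ways.
\end{cor}

The word ``bounded'' in Theorem \ref{ExistenceThm} cannot be replaced by
``continuous''.

\begin{prop}\label{ContinuityProp}{\rm (Obstruction to continuous solutions)}
Let $n=1$, let $\omega_{\vp_0}$ be real-analytic, and let
$\dot\vp_0\in C^\infty(M)$. If these data admit a continuous weak geodesic,
then the level curves of $\dot\vp_0$ are real-analytic on a dense open subset
of $\{d\dot\vp_0\ne0\}$.
\end{prop}

\subsection{Minkowski subsolutions and convex integration}

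From now on we take $\omega_{\vp_0}$ as the reference form, so that $\vp_0=0$,
and we write
$$
f:=\dot\vp_0,\qquad \Mo:=\{df\neq0\}.
$$
For a smooth path $u_s$ in $\calH_\omega$, let $g_s^*$ be the quadratic form
$\xi\mapsto|\xi^{1,0}|^2_{\omega_{u_s}}$ on $T^*M$, and put
$e(u):=\ddot u-g^*_s(d\dot u)$. Then
\begin{equation}\label{eEq}
(\pi_2^\star\omega+\ddbar u)^{n+1}
=\tfrac{n+1}{2}\,e(u)\,ds\wedge dt\wedge\omega_{u_s}^n ,
\end{equation}
and $u$ is $\pi_2^\star\omega$-psh exactly when $e(u)\ge0$.

\begin{definition}\label{MinkDef}
A {\rm Minkowski subsolution} on $[0,T_0]$ is a smooth path $u_s$ in
$\calH_\omega$, with $u_0=0$ and $\dot u_0=f$, such that:
\begin{enumerate}
\item[(i)] $u_s=sf$ and $e(u)=0$ at the points of $M\setminus\Mo$;
\item[(ii)] on $[0,T_0]\times\Mo$ one has $\ddot u>0$ and
$$
m:=\frac{e(u)}{\ddot u}\,\frac{\omega_{u_s}^n}{\omega^n}=s^N c(s,x),
$$
where $N>n$ is an integer and $c$ is smooth and positive;
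\item[(iii)] $(\ddot u^{-1}\partial_s)^2\,m^{1/n}>0$ on $(0,T_0]\times\Mo$.
\end{enumerate}
\end{definition}

Condition (iii) says that, at each point, $m^{1/n}$ is a convex function of the
velocity $\lambda=\dot u$. The exponent is that of Minkowski's determinant
inequality. The next theorem reduces the Cauchy problem to these strict
inequalities.

\begin{thm}\label{FlexThm}{\rm (Flexibility)}
Let $u$ be a Minkowski subsolution on $[0,T_0]$, and let $T=\kappa T_0$ with
$0<\kappa<1$. Then $u$ is the limit in $L^1([0,T]\times M)$ of bounded weak
geodesics $\vp$ on $[0,T]$ that satisfy
\begin{equation}\label{SandwichEq}
sf\le\vp_s\le\kappa\, u_{s/\kappa}.
\end{equation}
\end{thm}

\begin{prop}\label{SubProp}
All Cauchy data sufficiently close in $C^\infty$ to those of a smooth geodesic
on $[0,T_0]$ admit a Minkowski subsolution on $[0,T_0]$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{ExistenceThm} and \ref{StabilityThm}]
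Apply Theorem \ref{FlexThm} to the subsolution $u$ of Proposition
\ref{SubProp}. The bound \eqref{SandwichEq} gives \eqref{DataEq}. If $f$ is not
constant, then $\Mo\ne\emptyset$, so $u$ is not a solution on any interval
$[0,T']$. A sequence of solutions converging to $u$ must therefore have
infinitely many different restrictions to $[0,T']$. This proves Theorem
\ref{StabilityThm}.

Applied to the constant geodesic on $[0,2]$, it yields $k$ and $c$ such that
the conclusions hold on $[0,1]$ whenever $\|f\|_{C^k}\le c$. Theorem
\ref{ExistenceThm} follows by rescaling $s$.
\end{proof}

We outline the proof of Theorem \ref{FlexThm}. The Legendre transform in $s$,
used as in Ross--Witt Nystr\"om \cite{RWN}, turns $u$ into a concave family
$\psi_\lambda$ of $\omega$-psh functions whose Monge--Amp\`ere density is $m$.
We sweep this mass into logarithmic poles by modifications that stay away from
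the hypersurfaces $\{f=\lambda\}$, which carry the Cauchy data. After the
inverse transform the poles become narrow wells of finite depth, and the swept
mass has disappeared.

There are two constraints. Concavity in $\lambda$ is preserved when the weights
of the poles are convex in $\lambda$, and this is the reason for condition
(iii). In addition, the mass that is left behind must again satisfy (iii), so
that the process can be repeated. We can arrange this where
$\omega+\ddbar\psi_\lambda$ depends on $\lambda$ essentially through a scalar
factor. When $n\ge2$ we first create such regions by adding rapid oscillations,
which implement the arithmetic--harmonic mean iteration.

The passage from strict subsolutions to solutions follows the pattern of convex
integration \cite{Na,MS,DS}. That method has been applied to the real
Monge--Amp\`ere equation, for very weak solutions that need not be convex
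\cite{LP}. Our solutions are psh and obey the comparison principle. Two
classical phenomena also lie behind the construction. One is the discontinuity
of the Monge--Amp\`ere operator in $L^1$, due to Cegrell \cite{Ce} and Lelong
\cite{Le}. The other is Wolff's replacement of area measure by point masses
with the same exterior potential \cite{Wo}.

\subsection{Toric data and the convex lifespan}

For torus-invariant data on a toric manifold, let $\Psi$ be the convex
potential of $\omega_{\vp_0}$ on the open orbit and let $\Psi^\star$ be its
Legendre transform. The \emph{convex lifespan} is
$$
\Tcvx=\sup\{s\,:\,\Psi^\star-sf\circ(\nabla\Psi)^{-1}\text{ is convex}\}.
$$
Rubinstein and Zelditch showed that the Legendre transform solution breaks down
at this time \cite{RZ2}, and that no admissible invariant $C^1$ solution lives longer
\cite[Theorem 1.12]{RZ3}. They left open whether some other weak solution does.

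\begin{thm}\label{ToricThm}{\rm (Solutions beyond the convex lifespan)}
For every $\eps>0$ there are smooth torus-invariant Cauchy data on
$\PP^1\times\PP^1$ with $\Tcvx<\eps$ and $\Tspan>1/\eps$.
\end{thm}

The solutions are not required to be torus-invariant. For toric data the
quantum lifespan of \cite{RZ1} equals $\Tcvx$ \cite[Theorems 1 and 2]{RZ1}. Its
conjectured equality with $\Tspan$ \cite[Conjecture 2.4]{RZ1} therefore fails
for these data. We do not determine the exact value of $\Tspan$ for general
data.

\subsection{Organization}
Minkowski subsolutions are constructed in Section \ref{SubSection}. Section
\ref{LegendreSection} reduces Theorem \ref{FlexThm} to a single step that
removes a fixed fraction of the Monge--Amp\`ere mass, and Section
\ref{MassSection} carries out that step. Corollary \ref{BranchCor} and
Proposition \ref{ContinuityProp} are proved in Section \ref{ExtensionSection},
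and Theorem \ref{ToricThm} in Section \ref{ToricSection}.

\section{Construction of subsolutions: Proof of Proposition \ref{SubProp}}
\label{SubSection}

We first rewrite condition (iii). Put $\vartheta=s\partial_s$ and
$$
p:=\vartheta\log m^{1/n}=(N+\vartheta\log c)/n .
$$
After multiplication by $s^2\ddot u^2m^{-1/n}$, condition (iii) becomes
\begin{equation}\label{CriterionEq}
p^2-p+\vartheta p-p\,\vartheta\log\ddot u>0 .
\end{equation}
This inequality also holds at $s=0$, because $N>n$.

\subsection{A Hamilton--Jacobi ansatz}
Let $\bar u$ be the given smooth geodesic, and let $\bar\gamma_s$ be its family
of quadratic forms $g_s^*$. For a smooth family $\gamma_s$ of positive
quadratic forms on $T^*M$, consider
\begin{equation}\label{HJEq}
\partial_s v=\gamma_s(dv),\qquad v_0=f,\qquad u_s:=\int_0^s v_\sigma\,d\sigma .
\end{equation}
For $\gamma=\bar\gamma$ and the data of $\bar u$, the solution is $u=\bar u$.
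By the method of characteristics, the graph of $dv_s$ is the image of the graph
of $df$ under a Hamiltonian flow on $T^*M$. A smooth solution exists as long as
this image projects diffeomorphically onto $M$, which is an open condition. So
for nearby $\gamma$ and nearby data, \eqref{HJEq} has a smooth solution on
$[0,T_0]$. It depends smoothly on parameters, and $\omega_{u_s}>0$.

The flow fixes the zero section pointwise. Hence $dv_s$ vanishes exactly on
$M\setminus\Mo$, and $v_s=f$ there. This gives (i), and also
$\ddot u=\gamma(dv)>0$ over $\Mo$. Moreover,
\begin{equation}\label{mEq}
m=\frac{(\gamma_s-g_s^*)(\hat\xi)}{\gamma_s(\hat\xi)}\,
\frac{\omega_{u_s}^n}{\omega^n},\qquad \hat\xi:=\frac{dv}{|dv|}.
\end{equation}
Differentiating \eqref{HJEq} gives $\partial_s\,dv=B_s\,dv$, where
$B_s\xi=(\nabla\gamma_s)(dv,\xi)+2\gamma_s(\nabla dv,\xi)$ is a smooth
endomorphism of $T^*M$ over all of $M$. Consequently
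\begin{equation}\label{DirectionEq}
|\partial_s\hat\xi|+|\partial_s^2\hat\xi|+|\partial_s\log\ddot u|\le C
\quad\text{on }[0,T_0]\times\Mo,
\end{equation}
uniformly for $\gamma$ and the data in a small neighborhood of those of $\bar u$.

\subsection{The unperturbed data}\label{UnperturbedSubsection}
Keep the data of $\bar u$ and take $\gamma=(1+\delta s^N)\bar\gamma$. Until $N$
is fixed, constants are independent of $N$. The tensor $\gamma-g^*$ vanishes at
$\delta=0$, and vanishes to order $N$ at $s=0$. Therefore
$$
K:=\frac{\gamma-g^*}{\delta s^N}
$$
is smooth in $(\delta,s,x)$. The variation $w=\partial_\delta u|_{\delta=0}$
has zero Cauchy data and satisfies
$$
\partial_s\dot w=2\bar\gamma(d\dot{\bar u},d\dot w)+s^N\bar\gamma(d\dot{\bar u}).
$$
This is a linear transport equation for $\dot w$. Integrating it gives
$\|\dot w_s\|_{C^3}\le Cs^{N+1}/N$, and hence
$$
\|\partial_s^jw_s\|_{C^2}\le CN^{j-2}s^{N+2-j},\qquad j=0,1,2 .
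$$
At $\delta=0$ we have $K=\bar\gamma+s^{-N}Z$, where $Z$ is linear in
$\ddbar w_s$ with smooth coefficients that do not depend on $N$. Thus
$|\vartheta^j(K-\bar\gamma)|\le CN^{j-2}$ for $j=0,1,2$ at $\delta=0$.

For $N$ large and $0<\delta\le\delta(N)$ it follows that
\begin{equation}\label{KEq}
\tfrac12\bar\gamma<K<2\bar\gamma,\qquad |\vartheta K|+|\vartheta^2K|<C .
\end{equation}
By \eqref{mEq}--\eqref{KEq}, condition (ii) holds, and $\vartheta\log c$,
$\vartheta^2\log c$ and $\vartheta\log\ddot u$ are bounded independently of
$N$. Hence \eqref{CriterionEq} holds for $N$ large. We fix such an $N$, and
then $\delta$.

\subsection{Nearby data}
For nearby data $(\omega,f)$ take
$$
\gamma=(1+\delta s^N)\bar\gamma+\sum_{j<N}s^j\gamma^{(j)} .
$$
The coefficient of $s^j$ in the Taylor series of $g_s^*$ depends only on the
data and on the Taylor coefficients of $\gamma$ of order at most $j-2$. So the
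$\gamma^{(j)}$ can be chosen recursively to make $\gamma-g^*=O(s^N)$. They
depend continuously on the data in $C^\infty$, and vanish for the data of
$\bar u$. The tensor $K$ then also depends continuously on the data. Therefore
\eqref{KEq} persists in a neighborhood, and with it (ii) and
\eqref{CriterionEq}. This proves Proposition \ref{SubProp}.

\section{The Legendre transform in time: Proof of Theorem \ref{FlexThm}}
\label{LegendreSection}

Fix $u$ and $\kappa$ as in Theorem \ref{FlexThm}. We may assume
$\Mo\ne\emptyset$. Put $F=\dot u_{T_0}$ and
$$
R=\{(\lambda,x)\,:\,x\in\Mo,\ f(x)\le\lambda\le F(x)\},\qquad r:=\lambda-f(x).
$$
The substitution $\lambda=\dot u_s(x)$ is a diffeomorphism from
$[0,T_0]\times\Mo$ onto $R$. Define $\psi^0(\lambda,x)=u_s(x)-\lambda s$.

For a function $\psi(\lambda,x)$ we write
$A_\psi=\omega+\ddbar\psi(\lambda,\cdot)$. Suppose that $v$ is smooth with
$\ddot v>0$, and that $\psi=v-\lambda s$ with $\lambda=\dot v$. Differentiation
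gives
$$
\partial_\lambda\psi=-s,\qquad \partial_\lambda^2\psi=-\frac1{\ddot v},\qquad
A_\psi=\omega_{v_s}-\frac{\sqrt{-1}\,\partial\dot v\wedge\bar\partial\dot v}{\ddot v}.
$$
So $A_\psi>0$ if and only if $\omega_{v_s}>0$ and $e(v)>0$. In that case
\begin{equation}\label{MassEq}
A_\psi^n=\frac{e(v)}{\ddot v}\,\omega_{v_s}^n,\qquad
A_\psi^n\,d\lambda=e(v)\,\omega_{v_s}^n\,ds .
\end{equation}

\begin{definition}\label{StateDef}
A {\rm state} consists of a finite set $P\subset\Mo$ and a smooth function
$\psi$ on $R_P:=R\cap\{x\notin P\}$ such that:
\begin{enumerate}
\item[(S1)] $\psi=\psi^0$ outside a compact subset of $R\cap\{r>0\}$;
\item[(S2)] $A_\psi>0$ and $\partial_\lambda^2(A_\psi^n/\omega^n)^{1/n}>0$ on
$R_P\cap\{r>0\}$;
\item[(S3)] $\partial_\lambda^2\psi<\kappa\,\partial_\lambda^2\psi^0$ on $R_P$.
\end{enumerate}
Its {\rm mass} is the measure $\mass_\psi=A_\psi^n\,d\lambda$ on $R_P$.
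\end{definition}

The compact set in (S1) may meet the top boundary $\{\lambda=F(x)\}$. By
Definition \ref{MinkDef} and \eqref{MassEq}, $\psi^0$ is a state of finite
mass, with $P=\emptyset$. The following proposition is proved in Section
\ref{MassSection}.

\begin{prop}\label{StepProp}
There is $c_n\in(0,1)$, depending only on $n$, with the following property. For
every state $\psi$ of finite mass and every $\delta>0$ there is a state $\psi'$
such that
$$
\mass_{\psi'}(R)\le(1-c_n)\,\mass_\psi(R),\qquad \psi'\le\psi+\delta,\qquad
\int_{\Mo}\sup_\lambda|\psi'-\psi|\;\omega^n\le\delta .
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{FlexThm}]
To a state $\psi$ we associate, for $0\le s\le T$, the function
$$
v_s(x)=\max_{f(x)\le\lambda\le F(x)}\big(\psi(\lambda,x)+\lambda s\big),
\qquad x\in\Mo\setminus P,
$$
and we put $v_s=sf$ on $M\setminus\Mo$. At $r=0$ both $\psi$ and
$\partial_\lambda\psi$ vanish. Integrating (S3), we see that
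$-\partial_\lambda\psi$ increases strictly from $0$ to a value greater than
$\kappa T_0=T$, and that $\psi\le\kappa\psi^0$.

The first fact shows that the maximum is attained at the unique $\lambda$ with
$-\partial_\lambda\psi=s$. So $v$ is smooth over $\Mo\setminus P$ and is
related to $\psi$ as above. The second fact, together with the choice
$\lambda=f(x)$, shows that $v$ satisfies \eqref{SandwichEq}. Also
$\min f\le\dot v\le\max F$. By (S1), $v=u$ for $x$ outside a compact subset of
$\Mo$.

Thus $v$ is bounded and smooth on $S_T\times(M\setminus P)$, and it is
$\pi_2^\star\omega$-psh there by (S2). On the interior of the strip it extends
across $S_T\times P$ as a $\pi_2^\star\omega$-psh function. The extension
satisfies the same bounds and has the same Lipschitz constant in $s$. The
Monge--Amp\`ere measure of a bounded psh function does not charge analytic sets
\cite{BT}. By \eqref{eEq} and \eqref{MassEq},
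\begin{equation}\label{TotalMassEq}
\int_{(0,T)\times(0,1)\times M}(\pi_2^\star\omega+\ddbar v)^{n+1}
\le\tfrac{n+1}2\,\mass_\psi(R).
\end{equation}

Now start from $\psi^0$ and apply Proposition \ref{StepProp} repeatedly, with a
summable sequence $\delta_j$. This gives states $\psi^j$ whose masses tend to
zero. The associated functions satisfy
$$
v^0=u,\qquad v^{j+1}\le v^j+\delta_j,\qquad \|v^{j+1}-v^j\|_{L^1}\le T\delta_j .
$$
The sequence $v^j+\sum_{i\ge j}\delta_i$ decreases to a bounded
$\pi_2^\star\omega$-psh function $\vp$, which is Lipschitz in $s$ and satisfies
\eqref{SandwichEq}. The Monge--Amp\`ere operator is continuous along uniformly
bounded decreasing sequences \cite{BT}. So $\vp$ solves the HCMA, by
\eqref{TotalMassEq}. Finally, $\|\vp-u\|_{L^1}\le T\sum\delta_j$, which can be
made arbitrarily small.
\end{proof}

\section{Removing Monge--Amp\`ere mass: Proof of Proposition \ref{StepProp}}
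\label{MassSection}

Throughout this section $U\Subset\Mo\setminus P$ is a coordinate ball. We
assume that the coordinates, and a potential $\varrho$ of $\omega$, are defined
near $\overline U$. We regard $A=A_\psi$ as a Hermitian quadratic form on
$\CC^n$ and put
$$
h=(\det A)^{1/n}.
$$
Over $U$, the measure $\mass_\psi$ is a constant multiple of
$h^n\,dx\,d\lambda$, and the second condition in (S2) reads
$\partial_\lambda^2h>0$. For $G\subset\overline U$ and $a\ge0$ let
$$
G_a=\{(\lambda,x)\in R\,:\,x\in G,\ r\ge a\}.
$$
The $C^2_\lambda$ norm is the supremum of a function and of its first two
$\lambda$-derivatives. Conditions (S2) and (S3) are strict. On compact subsets
of $R_P\cap\{r>0\}$ they are therefore stable under changes of $\psi$ and $A$
that are small in $C^2_\lambda$.

\subsection{Switching on a perturbation}

Every perturbation must vanish near $r=0$. There is enough convexity near
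$r=0$ to switch one on, provided that this is done slowly in $\log r$.

\begin{lem}\label{SwitchLemma}
Let $\psi$ be a state, $a>0$ and $\Lambda>1$. There is a smooth function
$\zeta(r)$ with values in $[0,1]$, equal to $0$ near $r=0$ and to $1$ for
$r\ge a$, such that over $\overline U$ and for $r>0$,
$$
\partial_\lambda^2(\zeta h)\ge0,\qquad
\partial_\lambda^2\big((1+\beta\zeta^n)^{1/n}h\big)>0
$$
for every constant $\beta$ with $\Lambda^{-1}\le1+\beta\le\Lambda$.
\end{lem}

\begin{proof}
By (S1) and Definition \ref{MinkDef}(ii), near $r=0$ the function $h$ is
$r^{N/n}$ times a smooth positive function. Since $N>n$, we may decrease $a$ so
that $h\le rh'\le Ch$ and $r^2h''\ge h/C$ for $0<r\le a$. Here primes denote
$\lambda$-derivatives. For a function $k(r)$, with $k_j=(r\partial_r)^jk$,
\begin{equation}\label{SwitchEq}
r^2(kh)''=k\,r^2h''+k_1\,(2rh'-h)+k_2\,h .
\end{equation}
Let $Z$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$
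on $[1,\infty)$, convex on $(-\infty,\frac12]$, and with $Z(\frac12)>0$. Put
$\zeta(r)=Z(1+L^{-1}\log(r/a))$ with $L$ large.

The function $k=(1+\beta\zeta^n)^{1/n}$ is bounded below by a positive
constant, and $k_1,k_2=O(1/L)$. So \eqref{SwitchEq} is positive for $r\le a$.
The same argument applies to $k=\zeta$ where the argument of $Z$ is at least
$\frac12$. Where it is at most $\frac12$, all three terms in \eqref{SwitchEq}
are non-negative. For $r\ge a$ the function $k$ is a positive constant, and
(S2) applies.
\end{proof}

\subsection{Laminations}

Let $\mathcal P$ be the cone of positive Hermitian forms on $\CC^n$. For a
non-zero complex linear form $\alpha$, put
$\|\alpha\|_A^2=\sup_y|\alpha(y)|^2/A(y)$. For $\mu>1$, define the
\emph{lamination}
$$
L_{\alpha,\mu}:\mathcal P\to\mathcal P,\qquad
L_{\alpha,\mu}(A)=A+(\mu-1)\frac{|\alpha|^2}{\|\alpha\|_A^2}.
$$
Note that for every $\beta>-1$ the form $A+\beta|\alpha|^2/\|\alpha\|_A^2$ is
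positive and has determinant $(1+\beta)\det A$.

\begin{lem}\label{AlgebraLemma}
The map $A\mapsto(\det A)^{1/n}I$ is a limit, in $C^\infty$ on compact subsets
of $\mathcal P$, of maps of the form
$$
A\mapsto\big(L_J\cdots L_1(A)\big)\circ S,
$$
where $L_1,\dots,L_J$ are laminations and $S\in GL(n,\CC)$.
\end{lem}

\begin{proof}
Since $L_{\alpha\circ S,\mu}(A\circ S)=L_{\alpha,\mu}(A)\circ S$, the maps in
question form a semigroup. So does their closure $\mathcal G$.

Take $\alpha=y_1$ and $S=\operatorname{diag}(\mu^{-1/2},1,\dots,1)$, and let
$\mu\to\infty$. We find that $\mathcal G$ contains the determinant-preserving
map
$$
(\Pi_1A)(y)=\frac{|y_1|^2}{\|y_1\|_A^2}+A(0,y_2,\dots,y_n).
$$
Likewise it contains the analogous maps $\Pi_j$. The composition
$\Pi_n\cdots\Pi_1$ takes values in the diagonal forms.

Given a diagonal form with entries $a_1,\dots,a_n$, rotate the first two
coordinates by $\pi/4$ and then apply $\Pi_1$. The result is diagonal, with
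$(a_1,a_2)$ replaced by
$$
\Big(\frac{2a_1a_2}{a_1+a_2},\ \frac{a_1+a_2}2\Big).
$$
This operation preserves $a_1a_2$ and squares the number
$(\sqrt{a_2}-\sqrt{a_1})/(\sqrt{a_2}+\sqrt{a_1})\in(-1,1)$. Its iterates
therefore converge, locally uniformly with all derivatives, to the map that
replaces both entries by $\sqrt{a_1a_2}$.

Hence, in any diagonal-valued member of $\mathcal G$, we may replace two
entries by their geometric mean and remain in $\mathcal G$. In the coordinates
$\log a_j$, this replacement is the orthogonal projection onto a hyperplane
$\{\log a_i=\log a_j\}$. The product of these projections over all pairs fixes
the constant vectors and is a strict contraction on their orthogonal
complement. Its powers converge to the map that averages all the coordinates,
and the lemma follows.
\end{proof}

Next we show that a lamination can be realized on a set that carries almost all
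of the mass.

\begin{lem}\label{LaminationLemma}
Let $\psi$ be a state of finite mass, let $G\Subset U$ be open, and let
$0<b<a$ and $\delta>0$. For every lamination $L_{\alpha,\mu}$ there are a state
$\psi'$, with the same set $P$ and equal to $\psi$ outside a compact subset of $U$, and an open set
$G'\subset G$, such that
$$
\sup|\psi'-\psi|<\delta,\qquad
\|A_{\psi'}-L_{\alpha,\mu}(A_\psi)\|_{C^2_\lambda(G'_b)}<\delta,
$$
$$
\mass_{\psi'}(R)<\mass_\psi(R)+\delta,\qquad
\mass_{\psi'}(G'_a)>\mass_\psi(G_a)-\delta .
$$
\end{lem}

\begin{proof}
Fix a small $\delta'>0$. Choose a smooth, positive, doubly periodic function
$\rho$ on $\CC$ with mean value $1$, equal to $\mu$ on a periodic open set $O$
of density $(1-\delta')/\mu$. Let $Q$ be a periodic solution of
$Q_{z\bar z}=\rho-1$. Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and
$\chi=1$ on $G$. Let $\zeta$ be given by Lemma \ref{SwitchLemma}, with
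$\zeta=1$ for $r\ge b$ and with $\Lambda^{-1}\le\rho\le\Lambda$. Set
$$
\psi'=\psi+\eps^2\,\frac{\chi(x)\,\zeta(r)^n}{\|\alpha\|_A^2}\,
Q\big(\alpha(x)/\eps\big).
$$
The perturbation is supported in a fixed compact subset of $R_P\cap\{r>0\}$,
and it is $O(\eps^2)$ in $C^2_\lambda$. Moreover, in $C^2_\lambda$,
$$
A_{\psi'}=A+\beta\zeta^n\frac{|\alpha|^2}{\|\alpha\|_A^2}+O(\eps),\qquad
\beta:=\chi(x)\big(\rho(\alpha(x)/\eps)-1\big).
$$
The number $\beta$ does not depend on $\lambda$, and
$\Lambda^{-1}\le1+\beta\le\Lambda$. The main term is positive and has
determinant $(1+\beta\zeta^n)h^n$. By Lemma \ref{SwitchLemma} and compactness,
$\psi'$ is a state for small $\eps$.

Put $G'=\{x\in G:\alpha(x)/\eps\in O\}$. On $G'_b$ the main term equals
$L_{\alpha,\mu}(A)$, whose determinant is $\mu h^n$. As $\eps\to0$, the
function $\beta$ tends weakly to $0$, and $\mathbf 1_{G'}$ tends weakly to
$\frac{1-\delta'}{\mu}\mathbf 1_G$. Hence
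$$
\mass_{\psi'}(R)\to\mass_\psi(R),\qquad
\mass_{\psi'}(G'_a)\to(1-\delta')\,\mass_\psi(G_a).
$$
It remains to take $\delta'$, and then $\eps$, small enough.
\end{proof}

\subsection{Sweeping mass into poles}

Let $B_1$ be the unit ball of $\CC^n$, and put
$c_0=\operatorname{vol}(B_1)/(4\cdot6^{2n})$.

\begin{lem}\label{PoleLemma}
Let $\psi$ be a state of finite mass, let $G\Subset U$ be a ball, and let
$\delta>0$. There is a state $\psi'$, equal to $\psi$ outside $U$, such that
$$
\mass_{\psi'}(R)\le\mass_\psi(R)-\tfrac{c_0}8\,\mass_\psi(G_0),\qquad
\psi'\le\psi+\delta,\qquad\int_U\sup_\lambda|\psi'-\psi|\,\omega^n\le\delta .
$$
\end{lem}

This lemma implies Proposition \ref{StepProp}, with $c_n=c_0/16$. Indeed, by
the Vitali covering theorem there are finitely many coordinate balls
$G\Subset\Mo\setminus P$, with disjoint closures, over which lies at least half
of the mass. We enlarge them slightly to balls $U$ with disjoint closures, and
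apply the lemma in each one.

\begin{proof}[Proof of Lemma \ref{PoleLemma}]
Fix a smooth non-increasing function $\chi$ on $\RR$ that equals $\frac14$ near
$-\infty$, vanishes on a neighborhood of $[0,\infty)$, and satisfies
$$
0\le\beta_0(\xi):=-\tfrac1n\chi'(\xi)e^{-n\xi}\le\tfrac12 .
$$
Such a function exists because $\int_{-\infty}^0\frac n2e^{n\xi}d\xi=\frac12$.
Note that $\beta_0$ has compact support. Throughout the proof, $h$ denotes the
function $(\det A_\psi)^{1/n}$ of the given state in the given coordinates.

\smallskip
\noindent\emph{Step 1: the tolerance.}
Choose $0<a<\min_{\overline G}(F-f)$ with
$\mass_\psi(G_a)\ge\frac34\mass_\psi(G_0)$. Let $\zeta$ be given by Lemma
\ref{SwitchLemma} for this $a$ and $\Lambda=2$. Choose $b>0$ such that
$\zeta=0$ for $r\le3b$. By that lemma and compactness there is $\eta>0$ with
the following property at each point of $(\overline G)_b$:

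\begin{quote}
$(*)$ Suppose that $\tilde h$ and $\beta$ are functions of $\lambda$, that the
$2$-jet of $\tilde h-h$ is at most $\eta$, and that $0\le\beta\le\frac12$ and
$|\beta'|,|\beta''|\le\eta$. Then $\tilde h^n-\beta\zeta^nh^n$ is positive, and
its $n$-th root has positive second derivative.
\end{quote}

\smallskip
\noindent\emph{Step 2: making $A$ almost scalar.}
The values of $A_\psi$ on $(\overline G)_b$ form a compact subset of
$\mathcal P$. Let $\eta'>0$ be small. Choose $L_1,\dots,L_J$ and $S$ by Lemma
\ref{AlgebraLemma}, and then apply Lemma \ref{LaminationLemma} $J$ times with
sufficiently small errors. We obtain a state $\tilde\psi$ and an open set
$\tilde G\subset G$ such that, in the linear coordinates $S^{-1}x$,
\begin{equation}\label{ScalarEq}
\|A_{\tilde\psi}-hI\|_{C^2_\lambda(\tilde G_b)}<\eta',\qquad
\mass_{\tilde\psi}(\tilde G_a)\ge\tfrac12\mass_\psi(G_0).
\end{equation}
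At the same time $\sup|\tilde\psi-\psi|$ and the increase in total mass can be
made arbitrarily small.

We use the new coordinates from now on. Write
$A_{\tilde\psi}=\tilde h\hat A$ with $\det\hat A=1$. Then $\tilde h-h$ and
$\hat A-I$ are $O(\eta')$ in $C^2_\lambda(\tilde G_b)$, with constants that
depend only on $h$. In particular, we may assume that $\hat A\ge\frac12I$ and
$h^n\ge\frac12\tilde h^n$ there.

We extend $\tilde\psi$ and $h$ smoothly a little beyond $\lambda=F(x)$. The
strict inequalities above persist in a neighborhood. This allows us to evaluate
these functions at $(\lambda,q)$ whenever $(\lambda,x)\in R$ and $q$ is close
to $x$.

\smallskip
\noindent\emph{Step 3: freezing the coefficients.}
Let $\eps>0$ be small. Consider all points $q$ of the lattice $6\eps\ZZ^{2n}$
with $B(q,3\eps)\subset\tilde G$. These balls are disjoint. On each of them let
$y$ be the coordinate centered at $q$, and put $r_q=\lambda-f(q)$. Let
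$E(\lambda,y)$ be the difference between $\varrho+\tilde\psi$ and its Taylor
polynomial of degree two in $y$. Define
$$
\psi^\flat=\tilde\psi-\zeta_1(r_q)\,\chi_1(y/\eps)\,E(\lambda,y).
$$
Here $\zeta_1$ and $\chi_1$ are fixed cut-off functions: $\zeta_1=0$ below $2b$
and $\zeta_1=1$ above $3b$, while $\chi_1=1$ on $B(0,2)$ and $\chi_1$ has
compact support in $B(0,3)$.

The resulting changes in the function and in $A$ are $O(\eps)$ in
$C^2_\lambda$, uniformly in $q$, and are supported in $\tilde G_b$. So for
small $\eps$ the function $\psi^\flat$ is a state. It satisfies (S3) on
$\tilde G_b$ with a margin independent of $\eps$, and its total mass differs
from that of $\tilde\psi$ by $O(\eps)$. For $|y|\le2\eps$ and $r_q\ge3b$, the
function $\varrho+\psi^\flat$ equals $\tilde h\hat A(y)$ up to a pluriharmonic
function of $y$. Here and below $h$, $\tilde h$ and $\hat A$ are evaluated at
$(\lambda,q)$.

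\smallskip
\noindent\emph{Step 4: the poles.}
Put $\nu(\lambda)=\zeta(r_q)h$. This function is convex by Lemma
\ref{SwitchLemma}. Define
$$
w(\lambda,\xi)=-\int_\xi^0\Big[\big(\tilde h^ne^{n\sigma}+\nu^n\chi(\sigma)\big)^{1/n}
-\tilde he^\sigma\Big]d\sigma,
$$
and on the punctured ball around $q$ set
$$
\psi'=\psi^\flat+\eps^2w(\lambda,\xi),\qquad
\xi=\log\big(\hat A(y)/\eps^2\big).
$$
Elsewhere put $\psi'=\psi^\flat$, and add the centers $q$ to $P$. The function
$w$ is smooth, and it vanishes if $\xi\ge0$ or $r_q\le3b$. So the modification
takes place in the region where the coefficients are frozen, and (S1) holds.

We verify (S2). In that region $\varrho+\psi'$ equals $\eps^2\Phi$ up to a
pluriharmonic function, where $\Phi=\tilde he^\xi+w$. By construction
$$
\Phi_\xi^n=\tilde h^ne^{n\xi}+\nu^n\chi(\xi).
$$
Relative to $\hat A$, the form $A_{\psi'}$ has the eigenvalue
$\Phi_\xi e^{-\xi}>0$ with multiplicity $n-1$, and the remaining eigenvalue is
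$\Phi_{\xi\xi}e^{-\xi}$. Therefore
\begin{equation}\label{DetEq}
\det A_{\psi'}=\tfrac1n e^{-n\xi}\,\partial_\xi(\Phi_\xi^n)
=\tilde h^n-\beta_0(\xi)\,\zeta^nh^n .
\end{equation}
At fixed $y\neq0$, the first two $\lambda$-derivatives of $\xi$ are $O(\eta')$,
uniformly in $y$ and $\eps$. So $(*)$ applies with $\beta=\beta_0(\xi)$,
provided that $\eta'$ was chosen small enough in terms of $\eta$, $h$ and
$\chi$. This gives both conditions in (S2).

We verify (S3). For fixed $\xi$, the function $\Phi_\xi$ is the $\ell^n$ norm
of the pair $(\tilde he^\xi,\chi^{1/n}\nu)$. Both entries are non-negative
convex functions of $\lambda$, so $\Phi_\xi$ is convex in $\lambda$. Hence, for
$\xi\le0$,
$$
w_{\lambda\lambda}\le\tilde h''\int_\xi^0e^\sigma d\sigma\le\tilde h''.
$$
Since $\chi$ is constant near $-\infty$, the same description shows that
$\Phi_\xi$ is bounded and Lipschitz in $(\lambda,\xi)$ for $\xi\le0$. Thus
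$w_\xi$, $w_{\xi\xi}$ and $w_{\lambda\xi}$ are bounded. By the chain rule,
$\partial_\lambda^2(\psi'-\psi^\flat)\le C\eps^2$ at fixed $y$. This gives (S3)
for small $\eps$, so $\psi'$ is a state.

\smallskip
\noindent\emph{Step 5: the estimates.}
We have $-C|\xi|\le w\le0$ for $\xi\le0$. Hence $\psi'\le\psi^\flat$, and the
integral of $\sup_\lambda|\psi'-\psi^\flat|$ over $U$ is $O(\eps^2)$. Together
with Steps 2 and 3, this proves the last two assertions of the lemma.

Since $\det\hat A=1$,
$$
\int\beta_0(\xi)\,dy
=\eps^{2n}\operatorname{vol}(B_1)\int_{-\infty}^0\beta_0(\xi)\,ne^{n\xi}d\xi
=c_0(6\eps)^{2n}.
$$
By \eqref{DetEq}, passing from $\psi^\flat$ to $\psi'$ lowers the integral of
$\det A$ by at least
$$
c_0\sum_q(6\eps)^{2n}\int_{f(q)+a}^{F(q)-C\eps}h(\lambda,q)^n\,d\lambda .
$$
This is a Riemann sum over the open set $\tilde G$. Its lower limit as
$\eps\to0$ is at least
$c_0\int_{\tilde G_a}h^n\ge\frac{c_0}2\int_{\tilde G_a}\tilde h^n$. By
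\eqref{ScalarEq}, the mass therefore drops by at least
$\frac{c_0}4\mass_\psi(G_0)-o(1)$. The increase of mass in Steps 2 and 3 was
arbitrarily small, so the lemma is proved.
\end{proof}

This completes the proofs of Theorems \ref{ExistenceThm}, \ref{StabilityThm}
and \ref{FlexThm}.

\section{Extension and continuity of weak geodesics}
\label{ExtensionSection}

\subsection{Two-sided geodesics}

\begin{lem}\label{GlueLemma}
Suppose that $w$ is a bounded weak geodesic on each of $[-T,0]$ and $[0,T]$,
and that $sf\le w_s\le sf+Cs^2$ with $f$ smooth. Then $w$ is a bounded weak
geodesic on $[-T,T]$.
\end{lem}

\begin{proof}
For $K$ large, the function $sf+Ks^2$ is $\pi_2^\star\omega$-psh near
$\{s=0\}$. For $\eps>0$, the function $w+\eps|s|$ is $\pi_2^\star\omega$-psh
off $\{s=0\}$ and is continuous at the points of $\{s=0\}$. Near that set it
lies above $sf+Ks^2$, with equality on the set. After adding a local potential
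of $\omega$, it therefore satisfies the sub-mean inequality on small discs
centered there as well. Letting $\eps\to0$, we conclude that $w$ is
$\pi_2^\star\omega$-psh.

Let $\mathcal E$ be the Monge--Amp\`ere energy, that is, the primitive of
$\vp\mapsto\omega_\vp^n$. The distributional second derivative of
$\mathcal E(w_s)$ is a positive multiple of the push-forward to the $s$-axis of
the Monge--Amp\`ere measure of $w$, taken per unit length in $t$
\cite[\S6]{BBGZ}. So $\mathcal E(w_s)$ is affine on each half of the interval.
Since $\mathcal E$ is Lipschitz in the uniform norm,
$\mathcal E(w_s)=\mathcal E(sf)+O(s^2)$, and the two slopes agree. Hence the
Monge--Amp\`ere measure of $w$ vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BranchCor}]
For $s\ge0$ use a solution given by Theorem \ref{ExistenceThm}. For $s\le0$
use, in (i), the time reversal of a solution with velocity $-f$, and in (ii),
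the given smooth geodesic. Then apply Lemma \ref{GlueLemma}.
\end{proof}

\subsection{Continuous solutions on Riemann surfaces}

The argument below is the classical one involving a Schwarz function; compare
\cite{Sa}.

\begin{proof}[Proof of Proposition \ref{ContinuityProp}]
Let $\vp$ be a continuous weak geodesic on $[0,T]$ with data $(0,f)$. By
convexity in $s$, $\vp_s\ge sf$. If $\vp_T=Tf$ on an open set, then $\vp_s=sf$
there for all $s$, and plurisubharmonicity forces $df=0$ on that set. So the
open set $\Mo\cap\{\vp_T>Tf\}$ is dense in $\Mo$. Let $q$ be a point of it, and
put $\lambda=f(q)$ and $\Gamma=\{f=\lambda\}$.

By \cite{DR}, the continuous function
$\psi=\min_{0\le s\le T}(\vp_s-\lambda s)$ is the largest $\omega$-subharmonic
minorant of $\min(0,\vp_T-\lambda T)$. Near $q$ this obstacle is $0$, and
$\{\psi<0\}=\{f<\lambda\}$. Hence $\omega+\ddbar\psi=0$ on $\{f<\lambda\}$ near
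$q$, and $\psi$ is smooth up to $\Gamma$ from that side. Its normal derivative
into $\{f<\lambda\}$ is non-positive because $\psi\le0$. It is non-negative
because $\psi$ is $\omega$-subharmonic and vanishes on the other side. Thus
$d\psi=0$ on $\Gamma$.

Let $\varrho(z,\bar z)$ be a real-analytic local potential of $\omega$. Then
$\partial_z(\varrho+\psi)$ is holomorphic on $\{f<\lambda\}$ and equals
$\partial_z\varrho(z,\bar z)$ on $\Gamma$. Since $\varrho_{z\bar z}\ne0$, the
implicit function theorem gives a function $\Sigma$, holomorphic on that side
of $\Gamma$ and continuous up to it, with $\Sigma(z)=\bar z$ on $\Gamma$.

Let $\sigma$ map an upper half-disc conformally onto a one-sided neighborhood
of $q$, taking the diameter into $\Gamma$. It is smooth up to the diameter,
with non-vanishing derivative. The formula
$\overline{\Sigma(\sigma(\bar z))}$ extends $\sigma$ holomorphically to the
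lower half-disc. Hence $\Gamma$ is real-analytic near $q$.
\end{proof}

For example, there is no continuous weak geodesic if, in some chart,
$f=\operatorname{Im}z-a(\operatorname{Re}z)$ with $a$ smooth and nowhere
analytic.

\section{Beyond the convex lifespan: Proof of Theorem \ref{ToricThm}}
\label{ToricSection}

Let $M=\PP^1\times\PP^1$. On the open orbit put $x_j=\log|z_j|^2$, and let
$\omega$ have the potential $\Psi(x)=\sum_j\log(1+e^{x_j})$. For an invariant
path $u$, put $H=\nabla^2(\Psi+u_s)$ and $q=\nabla\dot u$. Then
\begin{equation}\label{ToriceEq}
e(u)=\ddot u-\frac{q_1^2}{H_{11}}
-\frac{(q_2-q_1H_{12}/H_{11})^2}{H_{22}-H_{12}^2/H_{11}} .
\end{equation}

The path $\Psi(x_1+s,x_2)-\Psi(x)$ is a smooth geodesic for all $s$, with
initial velocity $f^0=\partial_1\Psi$. By \S\ref{UnperturbedSubsection}, these
data have a Minkowski subsolution $u^0$ on $[0,T_0]$, where $T_0=2/\eps$. It
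depends only on $(s,x_1)$, since \eqref{HJEq} can be solved on the first
factor. Let $N$ and $c^0$ be as in Definition \ref{MinkDef} for $u^0$.

Fix $L>1/\eps$ and $\chi\in C_c^\infty(\RR^2)$ with $\chi=1$ near $0$. For
small $\eta>0$ put
$$
f=f^0+\eta^2L\,\chi(x)\cos(x_2/\eta).
$$
This function has the same critical set as $f^0$. Let $y=\nabla\Psi(x)$ be the
moment coordinates. At $x=(0,\pi\eta)$, the second $y_2$-derivative of
$\Psi^\star-sf$ tends to $4-16Ls$ as $\eta\to0$. So $\Tcvx<1/L<\eps$ for small
$\eta$. By Theorem \ref{FlexThm}, it remains to find a Minkowski subsolution on
$[0,T_0]$ with velocity $f$.

We look for it in the form
$$
u=u^0+\eta^2\,W(s,x,\theta,\eta),\qquad\theta=x_2/\eta,
$$
where $W$ is smooth up to $\eta=0$, periodic in $\theta$, and supported over
$\operatorname{supp}\chi$. Below, ``smooth'' refers to the variables
$(s,x,\theta,\eta)$. The quantities $q_1$ and $H_{11}$ differ from those of
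$u^0$ by $\eta^2$ times smooth functions. The quantities $q_2$, $H_{12}$ and
$H_{22}-\Psi_{22}-W_{\theta\theta}$ are $\eta$ times smooth functions. For
small $W$, formula \eqref{ToriceEq} therefore gives
$$
e(u)=e(u^0)+\eta^2\big(\ddot W-\mathcal N(W)\big).
$$
Here $\mathcal N$ is a smooth expression in $W$, $\dot W$ and their
$(x,\theta)$-derivatives, and $\mathcal N(0)=0$.

By solving recursively for Taylor coefficients, we find
$$
V=sL\chi\cos\theta+\sum_{j=2}^{N+1}s^jV_j(x,\theta,\eta)
\quad\text{with}\quad\ddot V-\mathcal N(V)=O(s^N).
$$
Put $W=\chi_0(s/\delta)V$, where $\chi_0$ is a cut-off function equal to $1$
near $0$ and to $0$ on $[1,\infty)$. Then $\vartheta^jW=O(\delta)$ for
$j=0,1,2$, together with all $(x,\theta)$-derivatives. So $\omega_{u_s}>0$ for
small $\delta$. Also, $e(u)-e(u^0)$ is $\eta^2s^N$ times a smooth function.

For fixed $\delta$, as $\eta\to0$, it follows that
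$$
\ddot u\to\ddot u^0,\qquad
c=m/s^N\to c^0\big(1+W_{\theta\theta}/\Psi_{22}\big)\big|_{\eta=0},
$$
uniformly in $(s,x,\theta)$ and with all $s$-derivatives. For $u^0$, the left
side of \eqref{CriterionEq} has a positive lower bound on the compact set
$[0,T_0]\times\operatorname{supp}\chi$. Replacing $u^0$ by $u$ changes it there
by $O(\delta)+o(1)$, and elsewhere $u=u^0$. Choosing first $\delta$ and then
$\eta$ small, we conclude that $u$ is a Minkowski subsolution. Thus
$\Tspan\ge T_0>1/\eps$, which proves Theorem \ref{ToricThm}.

\end{document}
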